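\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{lmodern}
\usepackage[textwidth=160mm,textheight=238mm,centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\PP}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\mathop{}\!\mathrm d}
\newcommand{\eps}{\varepsilon}
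\newcommand{\whmu}{\widehat\mu}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spn}{\operatorname{span}}

\title[Percolation does not preserve the Liouville property]{Percolation does not preserve the Liouville property: drift, entropy, and discontinuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Cayley graph on which simple random walk has positive drift, although the walk on the infinite cluster of Bernoulli bond percolation has zero drift for all $p<1$ close to $1$. We also construct a Cayley graph with zero drift whose infinite cluster has positive drift for an interval of parameters. This disproves the two speed conjectures of Benjamini, Lyons, and Schramm, as well as monotonicity of the entropy in $p$. Answering a question of Sakamoto, we show that drift and entropy can have uncountably many discontinuities in the supercritical phase, even on a nonamenable group.
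\end{abstract}

\maketitle

\section{Introduction}

Benjamini, Lyons, and Schramm \cite{BLS1999} proved that simple random walk has positive drift on the infinite percolation clusters of every nonamenable Cayley graph. They conjectured that percolation preserves both positivity and vanishing of the drift on all Cayley graphs. That is, the infinite clusters should have positive drift when the graph does \cite[Conjecture~1.4]{BLS1999}, and zero drift when the graph does \cite[Conjecture~1.5]{BLS1999}. A third conjecture predicts that the asymptotic entropy is nondecreasing in the percolation parameter \cite[Conjecture~4.10]{BLS1999}.

Sakamoto \cite{Sakamoto2026} recently proved that drift and entropy are continuous in the supercritical phase on hyperbolic groups, and asked whether either can be discontinuous on some other group \cite[Question~1.4]{Sakamoto2026}. In this paper, we disprove the three conjectures and answer this question affirmatively.

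To state the result, consider Bernoulli bond percolation with parameter $p>p_c$ on a Cayley graph, conditioned on the cluster of the identity being infinite. Let $P^\omega$ be the law of simple random walk $(X_n)$ on this cluster, and let $|\cdot|$ be the word length. The \emph{drift} $\ell(p)$ and the \emph{asymptotic entropy} $h(p)$ are the constants for which
\[
 \frac{|x_n|}{n}\to\ell(p),\qquad -\frac1n\log P^\omega(X_n=x_n)\to h(p)
\]
for almost every environment $\omega$ and path $(x_n)$. The value $p=1$ gives the walk on the Cayley graph itself.

\begin{theorem}\label{thm:main}
There are Cayley graphs $G_1,G_2,G_3$ of finitely generated elementary amenable groups, each with $p_c\le1/2$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item On $G_1$, we have $\ell(1)>0$ and $h(1)>0$, but $\ell(p)=h(p)=0$ for all $p<1$ sufficiently close to $1$.
\item On $G_2$, we have $\ell(1)=h(1)=0$, but $\ell$ and $h$ are positive on a nonempty open subinterval of $(p_c,1)$.
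\item On $G_3$, both $\ell$ and $h$ are discontinuous at uncountably many points of $(p_c,1)$.
\end{enumerate}
There is also a nonamenable Cayley graph satisfying \textup{(iii)}.
\end{theorem}

A graph is \emph{Liouville} if all its bounded harmonic functions are constant. For Cayley graphs and their infinite clusters, this is equivalent to zero drift \cite[Theorem~1.6, Lemma~4.6]{BLS1999}. The theorem therefore has the following consequence.

\begin{corollary}\label{cor:liouville}
There is a non-Liouville Cayley graph whose infinite cluster is almost surely Liouville for all $p<1$ close to $1$. There is a Liouville Cayley graph whose infinite cluster is almost surely non-Liouville for an interval of parameters $p$.
\end{corollary}

All these examples come from one construction. We attach to the walk a ratio $\vartheta(p)$ of two effective conductivities, which is continuous and nonconstant in $p$. Given any nonempty compact set $J\subset(0,\infty)$, we build a group on which, for $p$ near $1$, the drift is positive exactly when $\vartheta(p)\in J$ (Theorem~\ref{thm:general}).

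\subsection{Related work}
The speed conjectures hold for nonamenable groups and for groups of subexponential growth \cite{BLS1999}. The closest earlier work in the remaining case is that of Chen and Peres \cite{ChenPeres2004} on lamplighter groups. They proved that zero drift is preserved for every $p>p_c$ when the base is recurrent, and that positive drift is preserved for $p>p_c(\Z^d)$ when the base is $\Z^d$ with $d\ge3$. Lyons and White \cite{LyonsWhite2023} disproved a companion of the entropy conjecture which concerns finite graphs at finite times.

For walks driven by a measure on a group, Erschler \cite{Erschler2011} found discontinuities of the entropy as the measure varies, and Forghani and Frisch \cite{ForghaniFrisch2026} showed that convex combinations of Liouville measures need not be Liouville. See \cite{Gournay2026} for the related stability problem for finitely supported symmetric measures. In our setting the generating set is fixed and the steps are dependent. Moreover, their law changes with the group being constructed.

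We borrow several ideas. The instability examples of T.~Lyons \cite{Lyons1987} and Benjamini \cite{Benjamini1991} for non-transitive graphs use the fact that comparable walks on a tree can follow different typical directions; Hermon and Kozma \cite{HermonKozma2024} use it for mixing times. Our groups are variants of lamplighter groups \cite{KV1983}, over an action of the kind introduced by Houghton \cite{Houghton1978}. They have finite groups placed at sparse distances, as in the work of Brieussel and Zheng \cite{BrieusselZheng2021}. The variational definition of conductivity comes from homogenization on $\Z^d$ \cite{DFGW1989}, where much more is known about its dependence on $p$ \cite{Mourrat2015,GuZhao2025}. The use of induced chains is in the spirit of \cite{BeltranLandim2010}.

\subsection{Questions}

Our estimates require $p$ to be close to $1$.

\begin{question}
Is there a non-Liouville Cayley graph whose infinite clusters are Liouville for every $p\in(p_c,1)$?
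\end{question}

\begin{question}
Do the speed conjectures hold for finitely presented groups, or for linear groups?
\end{question}

\subsection{Outline of the proof}
Our groups move particles along a cross, the union of the two coordinate axes of $\Z^2$. Each particle carries a lamp in a group $V\rtimes L$, where $V$ is a vector space over a finite field. The $L$-coordinate changes at marked points far out on the arms. At the centre, a switch adds a vector $\pm\eta v$, where $\eta$ is the current $L$-coordinate. Whether the entropy is positive is then decided by whether the dimension spanned by these vectors grows linearly.

The long excursions of a particle along the two axes occur at rates given by two effective conductivities. We prove this uniformly over a compact family of groups (Sections~\ref{sec:conductivity} and~\ref{sec:cross}), so that it applies to the group that we eventually construct. The ratio $\vartheta$ of the rates varies with $p$ because the edges in the two directions have different effective resistances.

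The main step is to find a module in which a walk with ratio in $J$ produces mostly independent vectors, while a walk with ratio in a disjoint set $I$ produces a span of much smaller dimension (Section~\ref{sec:modules}). We first find a weight function on a nonamenable group from which walks of the second kind collect a large weight far more often than walks of the first kind collect a moderate one. Both events are rare. We repeat the test on many nested scales, so that the first event typically occurs at some scale and the second at none. Generic linear maps then turn a large collected weight into a loss of dimension. In Section~\ref{sec:group}, we take the tensor product of a sequence of such modules and estimate the entropy and the drift.

\section{Preliminaries}

\subsection{A compact family of groups}
Fix a large multiple $d$ of $6$, to be specified in the proof of Proposition~\ref{prop:ratio}, and let $\Delta=\Z/d\Z$. Let $\cG$ be the set of marked groups
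\[
 \G=\G_0\times\Z^d\times\Delta,\qquad \G_0=\langle a_1,a_2,b,m\rangle,
\]
in which $b$ has order $3$, $m$ has order $5$, and the exponent sum of $a_i$ defines a homomorphism $x_i\colon\G\to\Z$ for $i=1,2$. We write $o$ for the identity and $z_1,\dots,z_d$ for the basis of $\Z^d$. We use the generating set
\[
 S=\{a_1^{\pm1},b^{\pm1},m^{\pm1},z_1^{\pm1},\dots,z_d^{\pm1}\}\cup a_2\Delta\cup a_2^{-1}\Delta,
 \qquad |S|=4d+6,
\]
and write $e_s$ for the edge from $o$ to $s$. The set $\cG$ is compact for local convergence of labelled Cayley graphs, and hence so is
\[
 \cP=\cG\times[9/10,1].
\]
Unless stated otherwise, $(\G,p)\in\cP$, and the constants $c,C>0$ depend only on $d$.

\subsection{Bernoulli percolation}
Let $\mu_p$ be the law of the percolation and $\E$ its expectation. The cosets of $\Pi=\langle z_1,z_2\rangle$ are copies of $\Z^2$, which we call \emph{planes}. In particular $p_c\le1/2$. Let $\pi(g)$ be the first of $g,gz_1,gz_1^2,\dots$ that lies in the infinite cluster of the percolation restricted to $g\Pi$.

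For $s\in S$, let $\varrho_s$ be the least $r$ for which $\pi(o)$ and $\pi(s)$ are joined by an open path in $\{o,s\}\cdot\{z_1^iz_2^j:|i|,|j|\le r\}$. Let $\gamma_s$ be the first shortest such path, in an ordering that does not depend on $\G$.

\begin{lemma}\label{lem:detours}
We have $\mu_p(\varrho_s\ge r)\le Ce^{-cr}$ and $\mu_p(\pi(o)\ne o)\le C(1-p)^4$. Almost surely, there is a unique infinite cluster $\cC$.
\end{lemma}

\begin{proof}
Call an edge of $\Pi$ good if it and its translate in $s\Pi$ are open. For $s\notin\Pi$, edges are good independently with probability at least $0.81>2/3$. By the Peierls argument, outside an event of probability $Ce^{-cr}$, the points $\pi(o)$ and $s^{-1}\pi(s)$ lie in the box of radius $r/2$, and a good circuit in the box of radius $r$ surrounds the smaller box. With the same error, some edge joining the two copies of the circuit is open. The planar infinite paths from $\pi(o)$ and $\pi(s)$ meet these copies, so $\varrho_s\le r$. For $s\in\Pi$, use an open circuit in $\Pi$. The second estimate is the usual contour bound.

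It follows that all points $\pi(g)$ lie in one cluster. By Harris' inequality, connection probabilities are bounded below, which implies uniqueness \cite[Theorem~4.1]{LyonsSchramm1999}.
\end{proof}

For an antisymmetric function $u$ on oriented edges, write $u(\gamma)$ for its sum along a path $\gamma$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:detour}
 u(\gamma_s)^2\le W_s\sum_e(1+|e|)^{-3}u(e)^2,\qquad W_s=C(1+\varrho_s)^5.
\end{equation}
Here $e$ runs over the edges of $\cC$ within $\Pi\cup s\Pi$, and $|e|$ is the distance from $o$ to $e$. The weights $(1+|e|)^{-3}$ are summable over these two planes, and each moment of $W_s$ is bounded uniformly on $\cP$.

\begin{lemma}\label{lem:coupling}
If $(\G_j,p_j)\to(\G,p)$, the percolations can be coupled so that, with probability tending to one, they agree on any fixed ball and have the same $\pi(o)$, $\gamma_s$, and $\1_{\{o\in\cC\}}$.
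\end{lemma}

\begin{proof}
Use the same uniform edge labels on the product of $\Pi$ with a growing ball of $\G/\Pi$. Since the percolation probability of $\Z^2$ is continuous, membership of a given vertex in its planar infinite cluster converges in probability. The claims about $\pi$ and $\gamma_s$ follow. Finally, either the cluster of $o$ is finite, or a finite open path joins $o$ to a planar infinite cluster. Both situations persist with probability tending to one.
\end{proof}

\subsection{Random walks and Dirichlet forms}
Let $\Omega^\infty=\{o\in\cC\}$ and $Z_p=\E[\deg(o)\1_{\Omega^\infty}]$, and let $\whmu_p$ have density $\deg(o)\1_{\Omega^\infty}/Z_p$ with respect to $\mu_p$. We write $\PP$ for the joint law of an environment sampled from $\whmu_p$ and the walk in it. Under $\PP$, the environment seen from the walk is a stationary reversible chain, and the steps $s_t=X_{t-1}^{-1}X_t$ form a stationary sequence. The constants $\ell(p)$ and $h(p)$ exist by Kingman's theorem and ergodicity; see \cite[Section~4]{BLS1999} and \cite[Section~5]{LyonsSchramm1999}.

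If $X_n$ lies with probability at least $1/2$ in a deterministic set of size $e^{\eps n}$ for all large $n$, then $h(p)\le\eps$. This observation and the Varopoulos--Carne bound \cite[Chapter~13]{LyonsPeres2016} give
\begin{equation}\label{eq:fundamental}
 \ell(p)^2/2\le h(p)\le\ell(p)\log|S|.
\end{equation}

An \emph{$S$-set} is a countable set $Y$ on which the letters $a_1,a_2,b,m$ act on the right by permutations, and $\Z^d\times\Delta$ acts trivially. We do not require the relations of $\G$ to hold. The steps of the walk drive a reversible chain on $\Omega^\infty\times Y$, equipped with the product of $\whmu_p$ and counting measure. Its Dirichlet form is
\[
 \cE(F)=\frac1{2Z_p}\sum_{y,s}\E\bigl[\1_{\{e_s\subset\cC\}}\nabla_sF(\cdot,y)^2\bigr],
 \qquad \nabla_sF(\omega,y)=F(s^{-1}\omega,ys)-F(\omega,y).
\]
We set
\[
 \widetilde F(\omega,y)=F(\pi(o)^{-1}\omega,y),\qquad \overline F(y)=\E\widetilde F(\cdot,y).
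\]
Note that $\widetilde F$ is defined for $\mu_p$-almost every $\omega$.

\begin{lemma}\label{lem:average}
We have $\sum_{y,s}(\E|\nabla_s\widetilde F(\cdot,y)|)^2\le C\cE(F)$ and $\|\overline F\|_2\le C\|F\|_2$.
\end{lemma}

\begin{proof}
The difference $\nabla_s\widetilde F(\omega,y)$ is the sum of the increments of $F$ along $\gamma_s$. These involve only the fibres over $y$ and $ys$, so the first bound follows from \eqref{eq:detour} and Cauchy--Schwarz. For the second, split according to the value of $\pi(o)$ and use $\sum_k\mu_p(\pi(o)=z_1^k)^{1/2}\le C$.
\end{proof}

\section{Effective conductivities}\label{sec:conductivity}

In this section, we define the ratio $\vartheta$ and show that it is continuous and nonconstant.

A \emph{form} is a family $u=(u_s)_{s\in S}$ in $L^2(\mu_p)$ such that $u_s(\omega)=-u_{s^{-1}}(s^{-1}\omega)$, and $u_s=0$ unless $e_s\subset\cC$. It assigns the value $u_s(g^{-1}\omega)$ to the oriented edge $(g,gs)$. It is \emph{closed} if its sum around every cycle of $\cC$ vanishes. We put $\|u\|^2=(2Z_p)^{-1}\sum_s\E u_s^2$. Let $\dd x_i$ and $\nabla\chi$ be the forms whose values on $\{e_s\subset\cC\}$ are $x_i(s)$ and $\chi(s^{-1}\omega)-\chi(\omega)$. Define
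\[
 \kappa_i(\G,p)=\inf_\chi\|\dd x_i+\nabla\chi\|^2,\qquad \vartheta(\G,p)=\frac{\kappa_2(\G,p)}{\kappa_1(\G,p)}.
\]
The infimum is over bounded measurable $\chi$, or equivalently over \emph{local} $\chi$, meaning those that depend on finitely many edges. In the next subsection we drop the index $i$. Since $x(\pi(g))=x(g)$, every form $u=\dd x+\nabla\chi$ satisfies
\begin{equation}\label{eq:mean}
 \E u(\gamma_s)=x(s)\qquad(s\in S).
\end{equation}
Together with \eqref{eq:detour}, this gives $\kappa_i\in[c_0,1]$ for a constant $c_0>0$.

\subsection{Continuity and long wires}

\begin{lemma}\label{lem:closed}
Every closed form $u$ satisfying \eqref{eq:mean} has $\|u\|^2\ge\kappa$.
\end{lemma}

\begin{proof}
We show that $v=u-\dd x$ is a limit of gradients. Let $v(g,g')$ be its sum along any open path between $g,g'\in\cC$. Let $M_n$ denote the average over translations by $z_3^k$, $0\le k<n$, and define on $\Omega^\infty$
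\[
 \chi_n=-\frac1n\sum_{k<n}v\bigl(o,\pi(z_3^k)\bigr).
\]
As $z_3$ is central, $\nabla_s\chi_n=v_s-M_n[v(\gamma_s)]$ on $\{e_s\subset\cC\}$. The last term tends to zero almost surely, by \eqref{eq:mean} and the ergodic theorem. Also, $\chi_n+v(o,\pi(o))$ has $L^1$ norm $O(n)$. Hence the truncation $\chi_n'$ of $\chi_n$ to $[-n^2,n^2]$ satisfies $\nabla\chi_n'\to v$ in probability.

By \eqref{eq:detour}, $v(\gamma_s)^2\le W_s\Psi_s$ with $\Psi_s\in L^1$. On the event $\{M_nW_s\le2\E W_s\}$, we therefore have
\[
 (\nabla_s\chi_n')^2\le2v_s^2+CM_n\Psi_s,
\]
and the right side is uniformly integrable. The translates of $W_s$ by powers of $z_3$ are $1$-dependent and have all moments. So the complementary event has probability $O(n^{-5})$, and on it $(\nabla_s\chi_n')^2\le4n^4$. Thus $\nabla\chi_n'\to v$ in $L^2$.
\end{proof}

A \emph{wire} of length $n$ is the interval $\{0,\dots,n\}$ in the $S$-set $\Z$, on which $s$ acts by adding $x(s)$. For a function $F$ on $\Omega^\infty\times\{0,\dots,n\}$, the energy $\cE(F)$ includes only the increments with both ends in the wire.

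\begin{proposition}\label{prop:wire}
The function $\kappa$ is continuous on $\cP$. For every $\eps>0$ there is $n_0$ such that, for all $(\G,p)\in\cP$ and all $F$ on a wire of length $n\ge n_0$,
\[
 n\,\cE(F)\ge(1-\eps)\,\kappa\,\bigl(\overline F(n)-\overline F(0)\bigr)^2.
\]
\end{proposition}

\begin{proof}
Let $(\G_j,p_j)\to(\G,p)$ and $n_j\to\infty$, and suppose that $\overline F_j(n_j)-\overline F_j(0)=n_j$. We claim that
\begin{equation}\label{eq:wire-limit}
 \liminf_j\cE(F_j)/n_j\ge\kappa(\G,p).
\end{equation}
We may assume that $\cE(F_j)/n_j$ has a finite limit. Define a form by
\[
 u_{j,s}=\1_{\{e_s\subset\cC\}}\,\frac1{n_j}\sum_k\nabla_sF_j(\cdot,k),
\]
summing over the $k$ for which $k$ and $k+x(s)$ lie in the wire. Then $\|u_j\|^2\le(n_j+1)\cE(F_j)/n_j^2$. Each single increment of $F_j$ has $L^2$ norm $O(n_j^{1/2})$. Around a fixed open cycle, all but boundedly many increments cancel, so the sum of $u_j$ around it tends to zero in $L^2$.

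Similarly, $n_ju_j(\gamma_s)$ differs from $\sum_k\nabla_s\widetilde F_j(\cdot,k)$ by at most one increment for each edge of $\gamma_s$. The latter sum has mean $n_jx(s)$. By \eqref{eq:detour}, $\E u_j(\gamma_s)\to x(s)$.

Along a subsequence, $\E[u_{j,s}\phi]\to\E[u_s\phi]$ for every local $\phi$, for some functions $u_s\in L^2(\mu_p)$ on the limit group. By Lemma~\ref{lem:coupling}, $u$ is a closed form with $\|u\|\le\liminf\|u_j\|$. It satisfies \eqref{eq:mean}, because the indicators $\1_{\{e\in\gamma_s\}}$ converge in $L^2$ under the coupling and have uniformly summable $L^2$ norms. Lemma~\ref{lem:closed} gives \eqref{eq:wire-limit}.

Local test functions and Lemma~\ref{lem:coupling} show that $\kappa$ is upper semicontinuous. Applying \eqref{eq:wire-limit} to $F_j(\omega,k)=k+\chi_j(\omega)$, with $\chi_j$ nearly optimal, gives lower semicontinuity. The uniform inequality now follows from \eqref{eq:wire-limit} and compactness.
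\end{proof}

\subsection{Dependence on the percolation parameter}

\begin{proposition}\label{prop:ratio}
If $d$ is large enough, then every $\G\in\cG$ satisfies $\vartheta(\G,1)=d$, and $\vartheta(\G,p)>d$ for all $p<1$ sufficiently close to $1$.
\end{proposition}

\begin{proof}
At $p=1$ we have $Z_1\kappa_1=1$ and $Z_1\kappa_2=d$.

We first compare effective resistances in the full Cayley graph. If $f$ is harmonic with finite energy, then $f(\cdot\,z_1)-f$ is harmonic and square summable, hence zero, and so $f$ is constant. Thus free and wired resistances agree \cite[Chapter~9]{LyonsPeres2016}. The resistance between $o$ and $s$ is
\[
 R_s=2\bigl(\mathsf G(o)-\mathsf G(s)\bigr)/|S|<1,
\]
where $\mathsf G$ is the Green function of simple random walk from $o$.

For $s\in a_2\Delta$, paths of lengths one and three give $|S|\mathsf G(s)\ge1+d^2/|S|^2$. Let $r_t$ be the return probability of the projection of the walk to $\Z\times\Z^d\times\Delta$ given by $x_2$ and the last two factors. Then $r_t\le6/|S|$ for $t\ge1$. Projecting $\Z^d$ onto $\Z^6$ also gives $r_t\le Ct^{-3}$, with $C$ independent of $d$. Every word representing $a_1$ contains the letter $a_1$, so
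\[
 |S|\mathsf G(a_1)\le1+\sum_{t\ge1}(t+1)r_t\to1\qquad(d\to\infty).
\]
We fix $d$ so that these bounds give $R_{a_1}>R_s$ for all $s\in a_2\Delta$ and all $\G\in\cG$. With $\bar p=1-p$, it remains to prove
\begin{equation}\label{eq:expansion}
 Z_p\kappa_1\le1-\frac{\bar p}{1-R_{a_1}}+o(\bar p),\qquad
 Z_p\kappa_2\ge d-\sum_{s\in a_2\Delta}\frac{\bar p}{1-R_s}-o(\bar p).
\end{equation}

For the first bound, let $\phi$ be finitely supported on $\G$, and put $\chi=\sum_g\1_{\{ge_{a_1}\text{ closed}\}}\phi(g^{-1})$. The expected energy per vertex of $x_1+\chi$ on all open edges is a polynomial in $\bar p$ with constant term $1$. Its linear coefficient is the total change of energy caused by closing $e_{a_1}$ alone. Since $x_1$ is harmonic, this change is
\[
 \sum_e\dd\phi(e)^2-\bigl(1+\dd\phi(e_{a_1})\bigr)^2.
\]
Its infimum over $\phi$ is $\min_t\{t^2/R_{a_1}-(1+t)^2\}=-1/(1-R_{a_1})$.

For the second bound, fix $\eps>0$. For each $s\in a_2\Delta$, choose a finitely supported unit flow $\psi_s$ from $o$ to $s$ that avoids $e_s$ and has energy at most $R_s/(1-R_s)+\eps$. Put $\gamma_s'=\psi_s$ if $e_s$ is closed, the support of $\psi_s$ is open, and $\pi$ fixes $o$ and $s$. Otherwise put $\gamma_s'=\gamma_s$. Let $\Theta$ be the form obtained by summing these flows and their equivariant translates. For $u=\dd x_2+\nabla\chi$, translation invariance and \eqref{eq:mean} give $Z_p\langle u,\Theta\rangle=d$. Hence $Z_p\kappa_2\ge d^2/\|\Theta\|_*^2$, where $\|\Theta\|_*^2=\frac12\sum_s\E\Theta_s^2$.

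Write $\Theta=\Theta_0+\Theta_1+\Theta_2$, where the three flows on the full graph are the sums of translates of
\[
 e_s,\qquad \1_{\{e_s\text{ closed}\}}(\psi_s-e_s),\qquad \gamma_s'-e_s-\1_{\{e_s\text{ closed}\}}(\psi_s-e_s).
\]
Then $\Theta_0$ is the gradient of $x_2$. It has squared norm $d$ and is orthogonal to $\Theta_1+\Theta_2$. By independence,
\[
 \|\Theta_1\|_*^2\le\bar p\sum_{s\in a_2\Delta}\Bigl(\frac1{1-R_s}+\eps\Bigr)+O(\bar p^2).
\]
The third summand is bounded on each edge, and is nonzero with probability $O(\bar p^2)$. Lemma~\ref{lem:detours} and the triangle inequality give
\[
 \|\Theta_2\|_*=O\Bigl(\sum_{r\ge1}r\min\{\bar p,e^{-cr}\}\Bigr)=o(\bar p^{1/2}).
\]
This proves \eqref{eq:expansion}.
\end{proof}

\section{The induced walk on a cross}\label{sec:cross}

In this section, we show that a particle on a cross converts the percolation walk into a Markov chain with rates $\kappa_1$ and $\kappa_2$.

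Let $\X\subset\Z^2$ be the union of the two coordinate axes. The letter $a_i$ translates the $i$th axis by one and fixes all other points. We index the four arms by their unit vectors $\alpha$, and write $\kappa_\alpha=\kappa_i$ when $\alpha$ lies on the $i$th axis. Let
\[
 \Phi=\Phi_1\times\Phi_2,\qquad \Phi_i=\Z/3\Z*\Z/3\Z,
\]
where the free factors of $\Phi_i$ have generators $\tau_\alpha$ indexed by the two arms of the $i$th axis. The identity of $\Phi$, and of its powers and quotients, is denoted by $1$.

Take integers $0<\rho_1<\dots<\rho_N$, called \emph{marks}, and a product $L=L_1\times\dots\times L_N$ of finite quotients of $\Phi$. We make $\X\times L$ an $S$-set. The letters $a_i$ act on $\X$, and $m$ acts trivially. At the point $\rho_i\alpha$, the letter $b$ multiplies the $L_i$-coordinate on the right by $\tau_\alpha$. Elsewhere it acts trivially.

Start a particle at $(0,1)$ and apply the steps of the walk. Let $0=T_0<T_1<\cdots$ be the times at which its position is $0$, and let $\eta_k$ be its $L$-coordinate at time $T_k$. We write $\eta[k,k']$ for the set of values taken during $[k,k']$, and use the same notation for other processes.

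Let $P$ be the first return kernel on $\Omega^\infty\times\{0\}\times L$. It is self-adjoint, and the Dirichlet principle states that
\begin{equation}\label{eq:trace}
 \cD(F):=\langle F,(1-P)F\rangle=\inf\{\cE(F'):F'\in L^2\text{ extends }F\}.
\end{equation}
This identity holds for the first return to any set. It follows by taking a Schur complement for the chain killed at a small rate and letting the rate tend to zero. Using the function $(1-|y|/r)_+$ on $\X$, as in \cite[Lemma~3.4]{ChenPeres2004}, we get
\begin{equation}\label{eq:escape}
 \PP(\text{the particle reaches distance $r$ before }T_1)\le C/r.
\end{equation}
In particular, all $T_k$ are finite, and $\eta$ has stationary increments.

\subsection{Comparison of Dirichlet forms}
Suppose that $\rho_i=\lambda_iR$, with integers $R$ and $\lambda_1<\dots<\lambda_N$. Put $\lambda_0=0$ and $\lambda_{N+1}=\infty$. We define a continuous-time walk $\zeta$ on $\Phi^N$, started at $1$. For each arm $\alpha$ and index $i$, a Poisson clock rings at rate
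\[
 \kappa_\alpha(\lambda_i^{-1}-\lambda_{i+1}^{-1}).
\]
At each ring, coordinates $1,\dots,i$ are multiplied on the right by independent uniform elements of $\langle\tau_\alpha\rangle$. We also write $\zeta$ for the image of this walk in $L$. Its Dirichlet form is
\begin{equation}\label{eq:limit-form}
 \cD_\infty(f)=\sum_\alpha\kappa_\alpha\min\sum_{i=1}^N\frac{\|f_i-f_{i-1}\|_2^2}{\lambda_i-\lambda_{i-1}},
\end{equation}
where $f_0=f$, and $f_i$ ranges over functions on $L$ invariant under right multiplication by $\tau_\alpha$ in coordinate $i$. To check this, diagonalize these $N$ commuting multiplications. On a joint eigenspace whose first nontrivial index is $i$, the arm $\alpha$ contributes $\kappa_\alpha\|f\|_2^2/\lambda_i$ to both sides.

\begin{lemma}\label{lem:comparison}
The following hold uniformly in $(\G,p)\in\cP$, $L$, and $(\lambda_i)$.
\begin{enumerate}[label=(\roman*)]
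\item As $R\to\infty$, $R\cD(f)\le(1+o(1))\cD_\infty(f)$ for all $f$ on $L$.
\item As $R\to\infty$, $R\cD(F)\ge(1-o(1))\cD_\infty(\overline F)$ for all $F\in L^2(\Omega^\infty\times L)$.
\item If $|F|\le1$ and $\cD(F)\to0$, then $\int F(\omega,l)\dd\whmu_p(\omega)-\overline F(l)\to0$ for every $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On each arm, place the minimizers $f_i$ from \eqref{eq:limit-form} at the marks and interpolate linearly. Beyond the last mark, let the function decay to zero at an arbitrarily small cost. Strictly between $\lambda_{i-1}R$ and $\lambda_iR$, add the slope times a local function $\chi$ that nearly attains $\kappa_\alpha$. Each site then contributes nearly $\kappa_\alpha$ times the squared slope, apart from boundedly many sites at the ends of each segment. By compactness and continuity of $\kappa$, finitely many choices of $\chi$ suffice for any given accuracy. So the ends contribute a relative error $O(1/R)$, and \eqref{eq:trace} gives the claim.

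(ii) Let $F'$ extend $F$. On the arm $\alpha$, let $f_i$ be the average of $\overline{F'}(\rho_i\alpha,\cdot)$ over $\langle\tau_\alpha\rangle$ in coordinate $i$, and let $f_0=\overline F$. For each $l\in L$, the points strictly between $\lambda_{i-1}R$ and $\lambda_iR$ form a wire, and these wires are disjoint. By Lemma~\ref{lem:average}, the values of $\overline{F'}$ at their ends differ from the corresponding values of $f_{i-1}$ and $f_i$ by errors whose squares sum to at most $C\cE(F')$. Proposition~\ref{prop:wire} gives, for large $R$,
\[
 \cD_\infty(\overline F)\le\frac{1+\eps}{1-\eps}R\,\cE(F')+\frac C\eps\cE(F').
\]

(iii) We may work along a convergent sequence in $\cP$. Extend $F$ so that $|F|\le1$ and $\cE(F)\to0$, and put $y=(0,l)$. Along any fixed word, the change of $\widetilde F$ tends to zero in $L^1$ by Lemma~\ref{lem:average}. So does the change of $F$, on the event that the word labels a path in $\cC$. By Lemma~\ref{lem:coupling}, the distance in $\cC$ from $o$ to a fixed point of $\pi$ is tight. At such a point $F$ and $\widetilde F$ agree. Thus $F(\cdot,y)-\widetilde F(\cdot,y)\to0$ in probability on $\Omega^\infty$.

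Let $\phi=\dd\whmu_p/\dd\mu_p$, and let $M_n$ be as in Lemma~\ref{lem:closed}. Since $yz_3=y$, for each fixed $n$ we have
\[
 \E[\phi F(\cdot,y)]=\E[\phi\widetilde F(\cdot,y)]+o(1)=\E[(M_n\phi)\widetilde F(\cdot,y)]+o(1).
\]
By Lemma~\ref{lem:coupling} and the ergodic theorem, the limit of $\E|M_n\phi-1|$ along the sequence tends to zero as $n\to\infty$.
\end{proof}

\subsection{The scaling limit}

\begin{proposition}\label{prop:limit}
Fix $L$, $(\lambda_i)$, and integers $0\le t_1<t_2$. As $R\to\infty$, the total variation distance between the laws of $\eta[t_1R,t_2R]$ and $\zeta[t_1,t_2]$ tends to zero, uniformly on $\cP$.
\end{proposition}

\begin{proof}
We work along a convergent sequence in $\cP$, so that the rates converge. For $f$ on $L$ and $\sigma>0$,
\[
 \langle f,(\sigma+R(1-P))^{-1}f\rangle=\sup_F\bigl\{2\langle f,F\rangle-\sigma\|F\|_2^2-R\cD(F)\bigr\}.
\]
This converges to the same supremum for $\cD_\infty$, taken over functions on $L$. Indeed, Lemma~\ref{lem:comparison}(i) gives the lower bound. The maximizer satisfies $|F|\le\|f\|_\infty/\sigma$ and $\cD(F)=O(1/R)$, so parts (ii) and (iii) and Jensen's inequality give the upper bound.

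Let $f$ be a normalized eigenfunction of $\cD_\infty$ with eigenvalue $\nu$. Its spectral measure for $R(1-P)$ therefore converges to the point mass at $\nu$, and $P^{\lfloor Rt\rfloor}f-e^{-\nu t}f\to0$ in $L^2$. By the Markov property, $(\eta_{\lfloor Rt\rfloor})$ converges to $\zeta$ in finite-dimensional distributions.

It remains to exclude short visits to other states. By Lemma~\ref{lem:comparison}(i),
\[
 R\,\PP(\eta_1\ne1)=R\cD(\1_{\{1\}})\le\cD_\infty(\1_{\{1\}})+o(1),
\]
and $\cD_\infty(\1_{\{1\}})$ is the jump rate of $\zeta$. Take a fine fixed grid in $[t_1,t_2]$. For large $R$, the expected number of jumps of the rescaled process then exceeds the expected number of grid intervals with different end values by an arbitrarily small amount. When these two numbers agree, every visited state is seen on the grid.
\end{proof}

\subsection{Returns in a large finite quotient}
We also need an estimate for times much longer than $R$. Identify $\Phi_1$ with the subgroup of index two in $\mathrm{PSL}_2(\Z)$. For a prime $q\ge5$, the group $\Lambda=\mathrm{PSL}_2(\F_q)$ is a quotient of $\Phi_1$, and hence of $\Phi$. The resulting Cayley graphs have a spectral gap bounded below independently of $q$, by Selberg's theorem; see also \cite{BourgainGamburd2008}.

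\begin{proposition}\label{prop:expander}
For every $\eps>0$, the following holds for all sufficiently large integers $A$. If there is a single mark $r\ge A$ and $L=\Lambda$, then, for every $q$ and every $(\G,p)\in\cP$,
\[
 \PP\bigl(1\in\eta[Ar,\,r|\Lambda|/A]\bigr)\le\eps.
\]
\end{proposition}

\begin{proof}
We may assume that $\sigma:=A/|\Lambda|\le1/A$. We use Lemma~\ref{lem:comparison} with $\lambda_1=1$ and $R=r$, and write $o(1)$ for quantities that tend to zero uniformly as $A\to\infty$. The spectral gap gives $\cD_\infty(g)\ge c\|g-\operatorname{av}g\|_2^2$, where $\operatorname{av}$ is the average on $\Lambda$. Let $f$ minimize $\cD_\infty$ subject to $f(1)=1$ and $\operatorname{av}f=0$. Then $\cD_\infty(f)\le C$ and $\|f\|_2\le C$.

Put $\mathcal B(F)=r\cD(F)+\sigma\|F\|_2^2$. Let $\psi(\omega,l)$ be the expectation of $(1+\sigma/r)^{-K}$ for the chain $P$ started at $(\omega,l)$, where $K\ge0$ is the hitting time of the fibre over $1$. Then $\psi$ minimizes $\mathcal B$ among functions equal to one on that fibre, so
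\[
 \mathcal B(\psi)\le\mathcal B(f)\le\cD_\infty(f)+o(1).
\]
By Lemma~\ref{lem:average}, $(\operatorname{av}\overline\psi)^2\le C\|\psi\|_2^2/|\Lambda|\le C/A$. Since $\overline\psi(1)=1$, we also have
\[
 \mathcal B(\psi)\ge(1-o(1))\cD_\infty(\overline\psi)\ge\cD_\infty(f)-o(1).
\]
Hence $\mathcal B(\psi-f)=\mathcal B(f)-\mathcal B(\psi)=o(1)$.

The operator $M=(Ar)^{-1}\sum_{k<Ar}P^k$ does not increase $\mathcal B$, and the spectral theorem gives $\mathcal B(Mf)\le(2/A+\sigma)\|f\|_2^2$. Thus $F=M\psi$ satisfies $\mathcal B(F)=o(1)$, and
\[
 \overline F(1)^2\le C\cD_\infty(\overline F)+2\|\overline F\|_2^2/|\Lambda|\le C\mathcal B(F)=o(1).
\]
By Lemma~\ref{lem:comparison}(iii), $\int F(\omega,1)\dd\whmu_p=o(1)$. This integral is at least $e^{-1}\PP(1\in\eta[Ar,r/\sigma])$.
\end{proof}

\section{Modules that separate ratios}\label{sec:modules}

This section concerns only the Markov chain $\zeta$, with arbitrary rates $\kappa_1,\kappa_2\in[c_0,1]$ and ratio $\vartheta=\kappa_2/\kappa_1$. We write $\mathbb P$ and $\E$ for its law and expectation. Throughout, $I$ and $J$ are disjoint compact subsets of $(0,\infty)$, and all choices are uniform in the rates.

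\subsection{A weight function}
Let $(\xi_t)_{t\in\mathbb R}$ be the two-sided version of $\zeta$ on $\Phi$ for $N=1$ and $\lambda_1=1$. In the general case, coordinate $i$ of $\zeta$ has the law of $(\xi_{t/\lambda_i})_{t\ge0}$. Since $\Phi$ is nonamenable,
\begin{equation}\label{eq:kesten}
 \mathbb P(|\xi_t|\le n)\le e^{Cn-c|t|}.
\end{equation}

\begin{lemma}\label{lem:weight}
For every $\eps>0$ there is an integer $K$ with the following property. For every $M$, there are $t_0\ge1$ and a finitely supported $w\colon\Phi\to\mathbb Q_{\ge0}$ with $w(1)=1$ such that
\begin{align}
 \mathbb P\Bigl(\int_0^{t_0}w(\xi_t)\dd t\ge M\Bigr)&\ge\frac12&&\text{if }\vartheta\in I,\label{eq:weight-I}\\
 \sum_gw(g)\,\mathbb P\Bigl(\int_{\mathbb R}w(g\xi_t)\dd t>K\Bigr)&\le\eps&&\text{if }\vartheta\in J.\label{eq:weight-J}
\end{align}
\end{lemma}

\begin{proof}
Choose a bounded open set $O\supset I$ whose closure misses $J$. In this proof, constants may depend on $O$. For integers $n_0=1$ and $n_l>2n_{l-1}$, put $B_0=\{1\}$ and
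\[
 B_l=\{(g_1,g_2)\in\Phi:n_l\le|g_1|\le2n_l,\ |g_2|/|g_1|\in O\},
 \qquad w=\sum_{l=0}^k\frac{\1_{B_l}}{n_l}.
\]

The two components of $\xi$ are copies of one walk with positive speed, run at rates $\kappa_1$ and $\kappa_2$. Their lengths therefore grow linearly with limiting ratio $\vartheta$, uniformly in the rates. If $\vartheta\in I$, the walk spends time at least $cn_l$ in $B_l$ before time $Cn_l$, with probability tending to one as $n_l\to\infty$. So \eqref{eq:weight-I} holds if we fix $k\ge M/c$ and take $n_1,\dots,n_k$ and $t_0$ large. If $\vartheta\in J$, then for each fixed $g$,
\begin{equation}\label{eq:miss}
 \mathbb P(g\xi\text{ hits }B_l)\to0\qquad(n_l\to\infty).
\end{equation}

For $g\in B_l$, the event in \eqref{eq:weight-J} requires that $g\xi$ spend time more than $Kn_l$ in $B_l$, or that it hit another of the sets. The set $B_l$ has diameter at most $Cn_l$ and size at most $e^{Cn_l}$. By \eqref{eq:kesten}, the first possibility contributes at most $\sum_lCe^{-(cK-C)n_l}$. We choose $K$, independently of $k$ and the $n_l$, so that this is at most $\eps/2$.

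For the second possibility, put $B_{<l}=\bigcup_{j<l}B_j$. The hitting probability of $g'$ from $g$ is symmetric in $g$ and $g'$. Hence the contribution is at most
\[
 \sum_{l=1}^k\sum_{g\in B_{<l}}\Bigl(\mathbb P(g\xi\text{ hits }B_l)+\frac2{n_l}\E\bigl|g\xi[0,\infty)\cap B_l\bigr|\Bigr).
\]
By the strong Markov property and \eqref{eq:kesten}, the last expectation is at most $Cn_l\,\mathbb P(g\xi\text{ hits }B_l)$. Using \eqref{eq:miss}, we choose $n_1,\dots,n_k$ successively so that the total is at most $\eps/2$.
\end{proof}

\subsection{From weights to dimension}
Let $\F=\F_5$. Consider a finite set of points with a sequence of successively coarser partitions, whose parts we call \emph{cells}. Give each cell a positive integer \emph{capacity}. For a set $E$ of points, let $r^-(E)$ be the largest size of a subset of $E$ that exceeds the capacity of no cell. Let $r^+(E)$ be the least cost of covering $E$ by cells and points, where a cell costs its capacity and a point costs one. The next lemma is the standard generic representation argument of matroid theory; compare \cite{PiffWelsh1970}.

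\begin{lemma}\label{lem:generic}
There are vectors $v(e)$ over a finite extension of $\F$, indexed by the points, such that $r^-(E)\le\dim\spn v(E)\le r^+(E)$ for every $E$.
\end{lemma}

\begin{proof}
Attach a line to each point, and to each cell a space whose dimension is its capacity. Choose a linear map from each of these spaces to the space of the next cell containing it. Let $v(e)$ be the image of the basis vector of $e$ in the direct sum of the spaces of the coarsest cells. The upper bound holds for all choices.

A set that exceeds no capacity is made independent by some choice of coordinate maps. Hence some minor of its vectors is a nonzero polynomial in the entries of the maps. Over a large enough finite extension, these finitely many polynomials can be made nonzero simultaneously.
\end{proof}

Given vectors $u_1,\dots,u_D$ in an $\F[L]$-module, and $Y\subset L$, we set
\[
 \rk Y=\frac1D\dim\spn\{gu_i:g\in Y,\ i\le D\}\le|Y|.
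\]

\begin{proposition}\label{prop:module}
For every $\eps>0$, the following holds for all sufficiently large integers $A$. For all $I,J$, all $\delta>0$, and every integer $H\ge1$, there are
\begin{itemize}
\item integers $1=\lambda_1<\dots<\lambda_N\le T$ with $\lambda_{i+1}\ge2\lambda_i$ and $T>A$,
\item a product $L$ of $N$ finite quotients of $\Phi$,
\item a finite-dimensional $\F[L]$-module $U$ and vectors $u_1,\dots,u_D\in U$,
\end{itemize}
such that the walk $\zeta$ on $L$ satisfies:
\begin{enumerate}[label=(\alph*)]
\item $\E\rk\zeta[0,T]\le\delta T$ if $\vartheta\in I$;
\item $\E\bigl[|\zeta[0,HT]|-\rk\zeta[0,HT]\bigr]\le\delta HT$ if $\vartheta\in J$;
\item $\mathbb P(1\in\zeta[A,HT])\le\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:kesten}, for large $A$ the walk $\xi$ visits $1$ after time $A$ with probability at most $\eps/2$. Let $\beta$ be a small reciprocal of an integer. Apply Lemma~\ref{lem:weight} with $\beta^3$ in place of $\eps$, and then with $M=K/\beta^2$. Put $|w|=\sum_gw(g)$ and $N=\lceil2|w|/\beta\rceil$. Choose the $\lambda_i$ and $T>A$ so that
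\[
 \sum_{i<N}8t_0\lambda_i/\lambda_{i+1}\le\beta,\qquad T\ge2t_0\lambda_N.
\]
We first work on $\Phi^N$. The total rate of all clocks is at most $4$.

\emph{Cells and masses.} Let $n_0$ be a common denominator of the values of $w$. Let $\cY$ be a set containing $n_0w(g)$ labelled copies of each $g\in\Phi$. Our points are the pairs $(g,y)\in\Phi^N\times\cY^N$. The cell of level $i$ containing $(g,y)$ is specified by
\[
 \bigl(g_iy_i^{-1};\ g_{i+1},y_{i+1},\dots,g_N,y_N\bigr),
\]
where the label of $y_i$ is forgotten in the first entry. These partitions are successively coarser, and left translations of $\Phi^N$ permute their cells. A cell of level $i$ is given capacity
\[
 c_i=n_0|\cY|^{i-1}K\lambda_i/\beta.
\]
For a fixed time interval, the \emph{mass} of $(g,y)$ is the time that $\zeta$ spends at $g$. The cell of level $i$ containing $(g,y)$ then has total mass
\begin{equation}\label{eq:mass}
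 n_0|\cY|^{i-1}\int\1_{\{\zeta_t^j=g_j\text{ for all }j>i\}}\,w(y_ig_i^{-1}\zeta_t^i)\dd t.
\end{equation}

\emph{The case $\vartheta\in I$.} Use the interval $[0,2T]$, and call a cell of level $i$ heavy if its mass is at least $c_i/\beta$. The maximal heavy cells are disjoint, so their capacities sum to at most $2\beta T|\cY|^N$.

Let $t\le T$ be zero or a ring time, and let $y$ be uniform in $\cY^N$. Let $\xi^{(i)}$ be the walk formed by the increments of coordinate $i$ at the rings of index exactly $i$ after time $t$. It is a copy of $\xi$ slowed by a factor in $[\lambda_i,2\lambda_i]$. The events
\[
 \Bigl\{y_i\text{ is a copy of }1,\ \int_0^{2t_0\lambda_i}w(\xi^{(i)}_{t'})\dd t'\ge M\lambda_i\Bigr\},\qquad1\le i\le N,
\]
are independent, and each has probability at least $1/(2|w|)$ by \eqref{eq:weight-I}. The probability that none occurs is at most $e^{-1/\beta}\le\beta$. Outside a further event of probability $\beta$, for every $i$ no clock of index greater than $i$ rings in $(t,t+2t_0\lambda_i]$. By \eqref{eq:mass}, the point $(\zeta_t,y)$ thus lies in a heavy cell with probability at least $1-2\beta$. Covering the remaining points singly, we obtain
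\begin{equation}\label{eq:upper-rank}
 \E\,r^+\bigl(\zeta[0,T]\times\cY^N\bigr)\le C\beta T|\cY|^N.
\end{equation}

\emph{The case $\vartheta\in J$.} Use the interval $[0,HT]$, and call a cell of level $i$ overloaded if its mass exceeds $\beta c_i$. From $\zeta[0,HT]\times\cY^N$, delete the points of mass less than $\beta$, and then the points in overloaded cells. The remaining set exceeds no capacity.

The expected number of intervals of length less than $\beta$ into which the rings cut $[0,HT]$ is at most $C\beta HT$. This bounds the first deletion. For fixed $t$ and uniform $y$, \eqref{eq:weight-J} and \eqref{eq:mass} show that $(\zeta_t,y)$ lies in an overloaded cell with probability at most $N\beta^3/|w|\le3\beta^2$. So the points of the second deletion have expected total mass at most $3\beta^2HT|\cY|^N$, and each has mass at least $\beta$. Therefore
\begin{equation}\label{eq:lower-rank}
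 \E\Bigl[|\zeta[0,HT]|\,|\cY|^N-r^-\bigl(\zeta[0,HT]\times\cY^N\bigr)\Bigr]\le C\beta HT|\cY|^N.
\end{equation}

\emph{The module.} The group $\Phi$ is residually finite. Take a finite quotient $\overline\Phi$ that is injective on a large ball, put $L=\overline\Phi^N$, and define cells in $L\times\cY^N$ by the same formula. Unless the number of rings before time $2HT$ is very large, the visited points and their partitions are unchanged. Thus, for a large enough ball, (c) holds, and \eqref{eq:upper-rank} and \eqref{eq:lower-rank} hold in $L$.

Lemma~\ref{lem:generic} gives vectors $v(g,y)$ in a space $U'$ over a finite extension $\F'$ of $\F$. Let $U$ be the space of functions $\phi\colon L\to U'$, with action $(g\phi)(l)=\phi(lg)$. As $u_1,\dots,u_D$, list the functions $f\,v(l,y)\1_{\{l\}}$, where $l\in L$, $y\in\cY^N$, and $f$ runs through a basis of $\F'$ over $\F$. Then
\[
 \rk Y=\frac1{|L|\,|\cY|^N}\sum_{l\in L}\dim_{\F'}\spn v(lY\times\cY^N).
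\]
Since $r^\pm$ are invariant under left translations, (a) and (b) follow when $\beta$ is small enough.
\end{proof}

\section{Construction of the groups}\label{sec:group}

In this section, we prove the following theorem and deduce the results of the introduction.

\begin{theorem}\label{thm:general}
There are $p_0\in[9/10,1)$ and $\ell_0>0$ with the following property. For every nonempty compact $J\subset(0,\infty)$, there is an elementary amenable $\G\in\cG$ such that, for all $p\in[p_0,1]$,
\[
 \ell(p)\ge\ell_0\quad\text{if }\vartheta(\G,p)\in J,\qquad
 h(p)=0\quad\text{if }\vartheta(\G,p)\notin J.
\]
For every $\eps>0$, there is also a nonamenable $\G\in\cG$ for which the same holds with $h(p)\le\eps$ in place of $h(p)=0$.
\end{theorem}

\subsection{One block}
We first replace the $D$ vectors of Proposition~\ref{prop:module} by a single vector, and return to the percolation walk.

\begin{proposition}\label{prop:block}
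For every $\eps>0$ there is an integer $A=A(\eps)$ with the following property. Let $I,J\subset(0,\infty)$ be disjoint compact sets, let $\delta>0$, and let $H\ge1$ and $r\ge A$ be integers. Then there are
\begin{itemize}
\item an integer $n$, and marks $r=\rho_0<\dots<\rho_N\le n$ with $\rho_{i+1}\ge2\rho_i$, carrying finite quotients of $\Phi$ with product $L$,
\item a finite-dimensional $\F[L]$-module $V$ and a nonzero $v\in V$,
\item a family $\mathcal V$ of subspaces of $V$ of dimension at most $\delta n$, with $\log|\mathcal V|+\log|L|\le\delta n$,
\end{itemize}
such that, for every $(\G,p)\in\cP$:
\begin{enumerate}[label=(\alph*)]
\item if $\vartheta(\G,p)\in I$, then $\eta[0,n]v$ lies in a member of $\mathcal V$ with probability at least $1-\delta$;
\item if $\vartheta(\G,p)\in J$, then $\PP\bigl(v\in\spn\eta[Ar,Hn]v\bigr)\le\eps$.
\end{enumerate}
\end{proposition}

\begin{proof}
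Choose $A$ so that Propositions~\ref{prop:expander} and~\ref{prop:module} hold with $\eps/4$. Apply Proposition~\ref{prop:module} with $2H$ and a small $\delta'$, obtaining $(\lambda_i)$, $T$, $L'$, $U$, and $u_1,\dots,u_D$. For a large prime $q\equiv2\pmod5$, put
\[
 \Lambda=\mathrm{PSL}_2(\F_q),\qquad R=\lfloor r|\Lambda|/A^2\rfloor,\qquad n=TR.
\]
Place $\Lambda$ at the mark $r$ and the factors of $L'$ at the marks $\lambda_iR$. Thus $L=\Lambda\times L'$. Let $\eta'$ be the projection of $\eta$ to $L'$. Since $L'$ is fixed as $q\to\infty$, Proposition~\ref{prop:limit} applies to $\eta'$.

The order of $\Lambda$ is prime to $5$, and its nontrivial irreducible complex representations have degree at least $(q-1)/2$. By Wedderburn's theorem, every nontrivial simple module occurs in $\F[\Lambda]$ with multiplicity at least $(q-1)/2\ge D$. Rounding all multiplicities up to multiples of $D$, we obtain a module $E$ and an embedding
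\[
 \F[\Lambda]\hookrightarrow E^D,\qquad D\dim E\le3|\Lambda|.
\]
Let $(f_1,\dots,f_D)$ be the image of $1$, and put $V=E\otimes U$ and $v=\sum_if_i\otimes u_i$.

For (a), the vectors $\eta[0,n]v$ lie in $E\otimes\spn\{gu_i:g\in Y,\ i\le D\}$, where $Y=\eta'[0,n]$. This space has dimension at most $3|\Lambda|\rk Y$, whose expectation is at most $12A^2\delta'n$ for large $q$. Let $\mathcal V$ consist of the spaces of this form with dimension at most $\delta n/2$. Markov's inequality gives (a) if $\delta'$ is small. Since $|\mathcal V|\le2^{|L'|}$, we have $\log|\mathcal V|+\log|L|=o(n)$ as $q\to\infty$.

For (b), let $Y\subset L'$. The map $\F^{\Lambda\times Y}\to V$ that sends $g$ to $gv$ factors as
\[
 \F[\Lambda]\otimes\F^Y\hookrightarrow E\otimes\F^D\otimes\F^Y\to E\otimes U.
\]
Its kernel therefore has dimension at most $3|\Lambda|(|Y|-\rk Y)$. Order the elements of $\eta[0,2Hn]$ by their last visits in $[0,2Hn]$. Call $g$ redundant if $gv$ is spanned by the vectors of later elements. The number of redundant elements is at most the dimension of this kernel for $Y=\eta'[0,2Hn]$. For large $q$, its expectation is thus at most $12|\Lambda|\delta'HT$.

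For $0\le k<Hn$, let $\mathcal R_k$ be the event that
\[
 \eta_kv\in\spn\eta[k+Ar,k+Hn]v\quad\text{and}\quad\eta_k\notin\eta[k+Ar,k+2Hn].
\]
On $\mathcal R_k$ the element $\eta_k$ is redundant, and each element arises in this way for at most $Ar$ values of $k$. By stationarity,
\[
 \PP(\mathcal R_0)\le\frac{12Ar|\Lambda|\delta'HT}{Hn}\le24A^3\delta'\le\eps/4
\]
if $\delta'$ is small. Finally, the intervals $[Ar,r|\Lambda|/A]$ and $[AR,2Hn]$ cover $[Ar,2Hn]$. Propositions~\ref{prop:expander}, \ref{prop:module}(c), and~\ref{prop:limit} give $\PP(1\in\eta[Ar,2Hn])\le3\eps/4$ for large $q$. This proves (b).

To ensure that $v\ne0$, replace $(V,v)$ by $(V\oplus\F,(v,1))$, and add the trivial summand to each member of $\mathcal V$.
\end{proof}

\subsection{The group}
Fix $J$, and put
\[
 I_j=\{t\in[1/j,j]:\operatorname{dist}(t,J)\ge1/j\},\qquad \eps_j=\frac{2^{-j}}{2|S|},\qquad A_j=A(\eps_j),\qquad r_1=A_1.
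\]
Inductively, apply Proposition~\ref{prop:block} to $\eps_j,I_j,J,r_j$, with
\[
 \delta_j=\Bigl(j\prod_{i<j}\dim V_i\Bigr)^{-1},\qquad H_j=(j+1)A_{j+1}^2.
\]
We obtain a block of marks, together with $n_j,L_j,V_j,v_j,\mathcal V_j$. Put $r_{j+1}=(j+1)A_{j+1}n_j$, so that $H_jn_j=A_{j+1}r_{j+1}$. In the resulting infinite sequence, each mark is at least twice the previous one.

Let $L=\bigoplus_jL_j$. Let $V$ be the direct limit of $V_1\otimes\dots\otimes V_j$ under tensoring with $v_{j+1}$, and let $v=\bigotimes_jv_j\in V$. We let the four letters act on $\X\times(V\rtimes L)$, and call the second coordinate the \emph{lamp}. The letters $a_1,a_2,b$ act as in Section~\ref{sec:cross}. At the point $0\in\X$, the letter $m$ multiplies the lamp on the right by $v$, and elsewhere it acts trivially. Let $\G_0$ be the group generated by these permutations, and let $\G=\G_0\times\Z^d\times\Delta$.

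The elements $b$ and $m$ have orders $3$ and $5$, and $x_i$ is the amount by which distant points of the $i$th axis are translated. Thus $\G\in\cG$, and \emph{all the preceding estimates apply to the percolation walk on $\G$ itself}.

A finitely generated subgroup of the kernel of $(x_1,x_2)\colon\G_0\to\Z^2$ moves only finitely many points of $\X$. Over all sufficiently distant points, it acts through an abelian group of exponent $3$. Since $V\rtimes L$ is locally finite, the subgroup is finite. Hence $\G$ is elementary amenable.

We place a particle with trivial lamp at every point of $\X$. An element of $\G_0$ is determined by the final positions and lamps of these particles. At each time, exactly one particle is at $0$. By stationarity, its subsequent motion and lamp increments have the same law as those of the particle that starts at $0$.

\subsection{Vanishing of the entropy}

\begin{proposition}\label{prop:zero}
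If $p\ge9/10$ and $\vartheta(\G,p)\notin J$, then $h(p)=0$.
\end{proposition}

\begin{proof}
We give a short binary description of $X_n$. For large $j$ we have $\vartheta(\G,p)\in I_j$. Put $k=n_j$. By \eqref{eq:escape}, the particle started at $0$ reaches distance $r_{j+1}$ before time $T_k$ with probability at most $C/j$. The $V$-coordinate of its lamp at time $T_k$ is a linear combination of $\eta[0,k]v$. By Proposition~\ref{prop:block}(a), with probability $1-O(1/j)$ the lamp lies in
\[
 \mathcal L_j=\bigcup_{V'\in\mathcal V_j}(V_1\otimes\dots\otimes V_{j-1}\otimes V')\times(L_1\times\dots\times L_j).
\]
Our choices of $\delta_j$ and $r_j$ give $\log|\mathcal L_j|=o(n_j)$.

Call the part of a trajectory between consecutive visits to $0$ a \emph{piece}. If a piece reaches $i$ marks, its lamp increment is either $\pm v$ or is specified by an arm and an element of $(\Z/3\Z)^i$. It thus has a prefix code of length $C(1+i)$. This length is integrable by \eqref{eq:escape}, since the reciprocals of the marks are summable.

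We encode the total increment of a \emph{run} of $k$ consecutive pieces by a flag, followed by its index in $\mathcal L_j$ if it lies there, and by the codes of its pieces otherwise. The code lengths of the pieces are identically distributed and integrable, and the second case has probability $O(1/j)$. So the expected code length of a run is $\beta_jk$, where $\beta_j\to0$.

Now fix $j$ and let $n\to\infty$. By reversibility, $2x_i(X_t)$ is a difference of a forward and a backward martingale increment, up to a bounded error \cite{LyonsZheng1988}. Both martingales have bounded steps. By Doob's inequality, with probability tending to one,
\[
 \max_{t\le n,\ i=1,2}|x_i(X_t)|<n^{2/3}.
\]
Assume that this holds. Particles starting at distance more than $n^{2/3}$ from $0$ never visit $0$. Their final states are determined by $x_1(X_n)$, $x_2(X_n)$, and the exponent sums modulo $3$ of the $b$-steps taken at each value of $x_1$ and at each value of $x_2$. These data take $O(n^{2/3})$ bits.

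For each of the other $O(n^{2/3})$ particles, divide its complete pieces into runs, using the cheapest of the $k$ possible offsets. The total cost of all runs is at most $1/k$ times the sum, over $t<n$, of the cost of the run that starts at time $t$. Its expectation is therefore at most $\beta_jn$. For each particle, the final position, the number of runs, the at most $2k$ remaining pieces, and the initial and final segments take $O(k\log n)$ bits. The coordinate in $\Z^d\times\Delta$ takes $O(\log n)$ bits.

By Markov's inequality, $X_n$ has a description of length at most $4\beta_jn+o(n)$ with probability at least $1/2$. Hence $h(p)\le4\beta_j$, and we let $j\to\infty$.
\end{proof}

\subsection{Positivity of the drift}

\begin{proposition}\label{prop:positive}
There are $p_0\in[9/10,1)$ and $\ell_0>0$, independent of $J$, such that $\ell(p)\ge\ell_0$ whenever $p\ge p_0$ and $\vartheta(\G,p)\in J$.
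\end{proposition}

\begin{proof}
Put $k_0=A_1r_1$, which does not depend on $J$. By Proposition~\ref{prop:block}(b), with probability at least $1-1/(2|S|)$ there are linear functionals $\phi_j$ on $V_j$ such that, for all $j$,
\[
 \phi_j(v_j)=1,\qquad \phi_j(\eta_kv_j)=0\quad\text{for }A_jr_j\le k\le A_{j+1}r_{j+1}.
\]
Their tensor product is a functional on $V$, and it shows that
\begin{equation}\label{eq:free}
 v\notin\spn\{\eta_kv:k\ge k_0\}.
\end{equation}

The $V$-coordinates of all lamps at time $n$ form the vector
\[
 \sum_{t<n:\ s_{t+1}=m^{\pm1}}\pm w_t\in\bigoplus_{\X}V.
\]
Here $w_t$ lies in the summand of the particle that is at $0$ at time $t$, and equals $lv$, where $l$ is the current $L$-coordinate of that particle. The vectors $w_t$ do not depend on the signs of the $m$-steps. Let $K_n$ be the dimension spanned by the vectors in this sum.

Call $t$ useful if $s_{t+1}=m^{\pm1}$ and \eqref{eq:free} holds for the process shifted by $t$. By Harris' inequality, $\PP(s_1=m^{\pm1})\ge2p/|S|$, so each time is useful with probability at least $1/(2|S|)$. From the useful times before $n$, we can select a proportion at least $1/k_0$ such that selected times of the same particle are at least $k_0$ visits apart. Their vectors are independent by \eqref{eq:free}. With $\beta=1/(4|S|k_0)$, the expectation of $K_n$ is thus at least $2\beta n$. As $K_n\le n$,
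\begin{equation}\label{eq:rank-positive}
 \PP(K_n\ge\beta n)\ge\beta.
\end{equation}

Let $\mathbf U$ be the uniform measure on $S^n$, and condition on the word with the signs of its $m$-steps forgotten. Then $X_n$ takes any given value with $\mathbf U$-probability at most $2^{-K_n}$. Define $\ell_0$ by $|S|^{\ell_0}=2^{\beta/2}$. The event $\mathcal A=\{K_n\ge\beta n,\ |X_n|\le\ell_0n\}$ then satisfies $\mathbf U(\mathcal A)\le|S|2^{-\beta n/2}$.

By convexity, the Kullback--Leibler divergence of the $\PP$-law of $(s_1,\dots,s_n)$ from $\mathbf U$ is at most
\[
 n\int\log\frac{|S|}{\deg(o)}\dd\whmu_p\le C(1-p)n.
\]
The entropy inequality gives, for large $n$,
\[
 \PP(\mathcal A)\le\frac{C(1-p)n+\log2}{(\beta n/2)\log2-\log|S|}.
\]
If $p_0$ is close enough to $1$, this is eventually at most $\beta/2$. With \eqref{eq:rank-positive}, we get $\PP(|X_n|>\ell_0n)\ge\beta/2$ for all large $n$, and so $\ell(p)\ge\ell_0$.
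\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The amenable case follows from Propositions~\ref{prop:zero} and~\ref{prop:positive}.

For the nonamenable case, fix a large integer $\rho$ and replace the lamp group by $(V\rtimes L)\times\Phi$. At the point $\rho\alpha$, let $b$ also multiply the new coordinate by $\tau_\alpha$. The resulting group lies in $\cG$. It is nonamenable, since the stabilizer of $0\in\X$ maps onto $\Phi$. The proof of Proposition~\ref{prop:positive} is unchanged.

In the proof of Proposition~\ref{prop:zero}, we must also record the new coordinate of each nearby particle. Its word length is at most two plus the number of pieces that reach distance $\rho$. By \eqref{eq:escape}, the expected extra cost is at most $Cn/\rho+o(n)$. Thus $h(p)\le C/\rho$ when $\vartheta(\G,p)\notin J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Theorem~\ref{thm:general}, using \eqref{eq:fundamental} to pass between drift and entropy. For (i), take $J=\{d\}$ and use Proposition~\ref{prop:ratio}.

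By Propositions~\ref{prop:wire} and~\ref{prop:ratio}, the function $\G\mapsto\max_{p\in[p_0,1]}\vartheta(\G,p)$ is continuous and greater than $d$ on the compact set $\cG$. So there is $\delta>0$ such that, for every $\G\in\cG$, the continuous function $\vartheta(\G,\cdot)$ takes every value in $[d,d+2\delta]$ on $[p_0,1]$. Taking $J=[d+\delta,d+2\delta]$ proves (ii).

For (iii), let $J$ be a Cantor set in $(d,d+2\delta)$. For $t\in J$, let $p_t<1$ be the largest parameter with $\vartheta(\G,p_t)=t$. These parameters are distinct, and $\ell(p_t)\ge\ell_0$ and $h(p_t)\ge\ell_0^2/2$. The image under $\vartheta(\G,\cdot)$ of any right neighbourhood of $p_t$ is a nondegenerate interval, which cannot lie in $J$. Thus $p_t$ is a limit of parameters at which $\ell=h=0$, and both functions are discontinuous at $p_t$. The same argument applies to the nonamenable group of Theorem~\ref{thm:general} with $\eps<\ell_0^2/2$.
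\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:liouville}]
Apply the equivalence between zero drift and the Liouville property to the graphs $G_1$ and $G_2$ and their infinite clusters.
\end{proof}

\end{document}
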